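\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Om}{\Omega}
\newcommand{\G}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\pa}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\wi}{\widetilde}
\newcommand{\M}{\mathcal M}
\newcommand{\Hn}{\mathcal H}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{\bf The inverse electromagnetic scattering problem\\ in a piecewise inhomogeneous medium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the scattering of time-harmonic electromagnetic waves by an obstacle buried in an unknown medium. The permittivity and the permeability are complex scalar functions, of class $C^{1,1}$ on each of finitely many unknown Lipschitz cells. We prove that the electric far field pattern at one frequency determines both coefficients, the obstacle and its mixed boundary condition. Neither absorption nor a contrast across the interfaces is required. The same proof gives uniqueness for Maxwell's equations from Cauchy data on an arbitrary open piece of the boundary. The main step is a continuation theorem for singular kernels of Schr\"odinger systems with bounded potentials. It follows a scheme introduced by OpenAI for the smooth anisotropic Calder\'on problem.
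\end{abstract}

\section{Introduction}

A time-harmonic electromagnetic wave is sent towards an impenetrable obstacle, and on its way it crosses a medium which is itself unknown. Let $k>0$ be the wave number of the surrounding free space. By a Lipschitz domain we mean a connected open set with compact boundary which is locally one side of a Lipschitz graph. The scatterer is described by a \emph{configuration} $(\Om,\eps,\mu,\mathscr B)$ with the following properties.
\begin{itemize}
\item[(A1)] $\Om\subset\R^3$ is an unbounded Lipschitz domain. The obstacle $\R^3\setminus\ov\Om$ may be empty or have several components.
\item[(A2)] Up to a null set, $\Om$ is a finite disjoint union of Lipschitz domains, called \emph{cells}. On each cell, the relative permittivity $\eps$ and permeability $\mu$ are restrictions of functions in $C^{1,1}(\R^3)$. Moreover $\Re\eps,\Re\mu\ge c>0$ and $\Im\eps,\Im\mu\ge0$, and $\eps=\mu=1$ outside a ball.
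\item[(A3)] Up to a null set, $\pa\Om$ is the union of two disjoint relatively open sets $\G_C$ and $\G_I$. An impedance $\lambda\in L^\infty(\G_I)$ with $\Re\lambda\ge c>0$ is given. We write $\mathscr B=(\G_C,\G_I,\lambda)$.
\end{itemize}
The cells need not be nested. They may meet along edges and may touch the obstacle. Let $\nu$ be the unit normal pointing into $\Om$, let $E_T=(\nu\times E)\times\nu$, and let $B_r$ be the ball of radius $r$ about the origin.

Given an incident plane wave
\[
E^i=ik(d\times q)\times d\,e^{ikx\cdot d},\qquad H^i=ik\,d\times q\,e^{ikx\cdot d},\qquad d\in S^2,\ q\in\R^3,
\]
the {\bf\em direct problem} asks for $E=E^i+E^s$ and $H=H^i+H^s$ such that
\begin{align}
&\curl E-ik\mu H=0,\quad \curl H+ik\eps E=0\quad\text{in }\Om,\label{maxwell}\\
&\nu\times E=0\quad\text{on }\G_C,\qquad \nu\times H=\lambda E_T\quad\text{on }\G_I,\label{bc}\\
&H^s\times x-|x|E^s\to0\quad\text{uniformly as }|x|\to\infty.\label{rc}
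\end{align}
The transmission conditions between cells are contained in \eqref{maxwell}, read in the sense of distributions. The electric far field pattern is defined by
$E^s(x)=|x|^{-1}e^{ik|x|}\{E^\infty(\hat x,d,q)+O(|x|^{-1})\}$, where $\hat x=x/|x|$.

The {\bf\em inverse problem} is to find the whole configuration from $E^\infty$ at the single wave number $k$. We prove in Theorem \ref{main} that it has at most one solution: $E^\infty$ determines $\Om$, $\eps$, $\mu$ and $\mathscr B$ under (A1)--(A3) alone.

Liu, Zhang \& Yang \cite{LZY}, building on H\"ahner \cite{Ha}, proved uniqueness when the obstacle lies in a homogeneous layer whose constants are known and whose wave number has positive imaginary part. After a rescaling of the fields in the layer, their model is a special case of ours. Yang, Zhang \& Zhang \cite{YZZ} recovered the outer surface of an inhomogeneous body regardless of its contents. Wu \& Yang \cite{WY} recovered the boundary Taylor series of smooth coefficients in the presence of an unknown obstacle. Deng, Liu \& Liu \cite{DLL} recovered an embedded obstacle, and also a piecewise homogeneous medium around it, from data at many frequencies.

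Without obstacles and interfaces, variable coefficients are determined by full data; see Colton \& P\"aiv\"arinta \cite{CP}, Ola, P\"aiv\"arinta \& Somersalo \cite{OPS} and, for $C^1$ coefficients, Caro \& Zhou \cite{CZ}. An obstacle acts as an inaccessible part of the boundary, so our problem is one with local data. The known results of that kind for Maxwell's equations assume that the inaccessible part is planar or spherical \cite{COS}, that the coefficients are known near the whole boundary \cite{BMR}, or that the measurement sets satisfy a geometric condition \cite{COST}. To our knowledge, an unknown variable medium and an obstacle inside it have not previously been recovered from electromagnetic data at one frequency. Corollary \ref{local} also treats an arbitrary boundary patch.

For scalar equations there has been decisive recent progress. Uhlmann \& Wang \cite{UW} obtained a local uniqueness result for the Schr\"odinger equation in three dimensions. OpenAI \cite{OA1} proved that a smooth Riemannian metric is determined by zero-frequency data on any boundary patch, and added a smooth unitary connection in \cite{OA2}. The plan of our local argument is that of \cite{OA1}: form a mixed Green kernel, continue it off a cross, and control its flux through shrinking spheres by comparing the operators that raise and lower the degree of spherical harmonics. No result of \cite{OA1,OA2} is used, since we need bounded complex matrix potentials and kernels with the stronger singularity of a dipole. To treat these, we reach small spheres by an inversion and linear Carleman weights, and we expand the flux in solutions of polynomial growth. The latter satisfy an exact recursion in which the potential is never differentiated.

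Section \ref{sec2} treats the direct problem, and Section \ref{sec3} proves the continuation theorem. The medium is determined in Section \ref{sec4}, and the obstacle with its physical property in Section \ref{sec5}.

\section{The direct scattering problem}\label{sec2}

For use in Corollary \ref{local} we also admit configurations with $\Om$ bounded. In that case we drop the conditions at infinity and assume that $\Im\eps>0$ on some nonempty open set. Write $u=(E,H)$ and
\[
\M u=(\curl H+ik\eps E,\ \curl E-ik\mu H).
\]
This operator is formally symmetric for the bilinear pairing $\int u\cdot u'$.

Suppose that $\M u=0$ in a region where $\eps,\mu\in C^{1,1}$, and put $a=\nabla\eps/\eps$. Since $\dive E=-a\cdot E$,
\[
\Delta E+(a\cdot\nabla)E+(E\cdot\nabla)a+ik\mu(a+\nabla\mu/\mu)\times H+k^2\eps\mu E=0,
\]
and $H$ satisfies a similar equation. Hence, as in \cite{CP,OPS}, the field $v=Su$ with $S=\diag(\eps^{1/2}I,\mu^{1/2}I)$ solves
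\begin{equation}\label{schr}
\Delta v+Qv=0
\end{equation}
with a bounded matrix $Q$. We use three standard facts about \eqref{schr}. The underlying estimates for $\Delta$ apply componentwise.
\begin{itemize}
\item[(F1)] Solutions belong to $H^2_{loc}\cap C^1$, and $\sup_{B_r}(|v|+r|\nabla v|)\le Cr^{-3/2}\|v\|_{L^2(B_{2r})}$ for bounded $r$.
\item[(F2)] If $r_1<r_2<r_3$ and $\log(r_2/r_1)/\log(r_3/r_1)<\vartheta<1$, then
\[
\|v\|_{L^2(B_{r_2})}\le C\|v\|_{L^2(B_{r_1})}^{1-\vartheta}\|v\|_{L^2(B_{r_3})}^{\vartheta}.
\]
This is the usual consequence of the Carleman estimate with weight $|x|^{-\tau}$. Chains of balls give unique continuation, and a similar inequality with some exponent on compact subsets of a connected domain.
\item[(F3)] For $\omega\in S^2$ and $\tau\ge\tau_0(\|Q\|_\infty)$ there is an operator $S_\tau$ on $L^2(B_5)$ with $(\Delta+Q)S_\tau g=g$, with $S_\tau(\Delta+Q)\phi=\phi$ for compactly supported $\phi\in H^2(B_5)$, and with $\|e^{-\tau\omega\cdot x}S_\tau g\|\le C\|e^{-\tau\omega\cdot x}g\|$. Indeed, $S_\tau=F_\tau(I+QF_\tau)^{-1}$, where $F_\tau$ is convolution with Faddeev's fundamental solution, whose weighted norm is $O(1/\tau)$ by \cite{SU}.
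\end{itemize}

The next lemma allows us to avoid the points where several interfaces meet.

\begin{lemma}\label{geom}
Let $P_1,\dots,P_L$ be Lipschitz domains, and let $W$ and $N$ be open sets with $N\cap\pa W\ne\emptyset$. Assume that every open $D\subset N$ with $|D\setminus W|=0$ lies in $W$. Then some $x_0\in N\cap\pa W$ has arbitrarily small connected neighbourhoods $D$ of one of the following types:
\begin{itemize}
\item[(i)] $D$ meets no $\pa P_l$;
\item[(ii)] $\Sigma=D\cap\pa W$ is a Lipschitz graph which divides $D$ into the connected sets $D^+=D\cap W$ and $D^-=D\setminus\ov W$. Each $D\cap\pa P_l$ is empty or equals $\Sigma$, and at least one equals $\Sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
For each $l$ in turn, either $N\cap\pa W\subset\pa P_l$, or we shrink $N$ around a point of $\pa W\setminus\pa P_l$ so that $N\cap\pa P_l=\emptyset$. Then choose any $x_0\in N\cap\pa W$. Suppose that $x_0\in\pa P_l$, and take a coordinate cylinder for $\pa P_l$ at $x_0$. Each side of the graph is contained in $W$ or disjoint from it. At least one side lies in $W$, and by hypothesis not both do. Thus $\pa W$ and $\pa P_l$ coincide near $x_0$, for every such $l$.
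\end{proof}

\begin{lemma}\label{ucp}
If $\M u=0$ in a connected open set $O\subset\Om$ and $u$ vanishes on a nonempty open subset, then $u=0$ in $O$.
\end{lemma}

\begin{proof}
Let $W$ be the largest open set on which $u=0$ almost everywhere. If $W\ne O$, apply Lemma \ref{geom} to the cells, with $N=O$. In case (i) the coefficients are $C^{1,1}$ in $D$. In case (ii), $u$ also solves the system in $D$ whose coefficients are the $C^{1,1}$ extensions of those in $D^-$. In both cases (F2) gives $u=0$ in $D$, a contradiction.
\end{proof}

Let $X$ consist of the fields $E$ which lie in $H(\curl)$ on bounded parts of $\Om$ and satisfy $\nu\times E\in L^2(\pa\Om)$ and $\nu\times E=0$ on $\G_C$. Let $f=(J,M)\in L^2(\Om)^6$ have bounded support, and let $g\in L^2(\G_I)$ be tangential. We seek a radiating $u=(E,H)$ with $E\in X$, $\curl E-ik\mu H=M$ and
\begin{equation}\label{weak}
\int_\Om(H\cdot\curl\phi+ik\eps E\cdot\phi)-\int_{\G_I}\lambda E_T\cdot\phi_T=\int_\Om J\cdot\phi+\int_{\G_I}g\cdot\phi_T
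\end{equation}
for all $\phi\in X$ of bounded support. For $g=0$ this means that $\M u=f$ with the condition \eqref{bc}, and we write $u=Rf$.

\begin{theorem}\label{wp}
This problem has a unique solution, which depends continuously on the data in $L^2$ of bounded sets. Any two solutions satisfy
\begin{equation}\label{recip}
\int_\Om f\cdot u'+\int_{\G_I}g\cdot E'_T=\int_\Om f'\cdot u+\int_{\G_I}g'\cdot E_T.
\end{equation}
\end{theorem}

\begin{proof}
For zero data and large $r$, testing with $\ov E$ in $\Om\cap B_r$ gives
\[
\Re\int_{|x|=r}\hat x\times E\cdot\ov H=-k\int(\Im\eps|E|^2+\Im\mu|H|^2)-\int_{\G_I}\Re\lambda|E_T|^2.
\]
By Rellich's lemma \cite{CK}, or by the absorption when $\Om$ is bounded, $u$ vanishes on an open set. Lemma \ref{ucp} then gives uniqueness.

For existence, add $i\eta$ with $\eta>0$ to $\eps$ and $\mu$. After eliminating $H$, the Lax--Milgram lemma gives a solution in $L^2(\Om)$. It suffices to bound it in $L^2(\Om')$ by the data as $\eta\to0$, where $\Om'=\Om\cap B_{3r}$ and $B_r$ contains the scatterer and the sources. If there is no such bound, we obtain solutions of norm one whose data tend to zero. By interior regularity and the Stratton--Chu formula on $|x|=2r$, a subsequence converges locally uniformly in $|x|>r$ to a radiating field. Testing with $\ov E$ bounds $E_T$ in $L^2(\pa\Om)$. Hence the weak limit solves the homogeneous problem and is zero.

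Write $E=E^0+\nabla\varphi$ with $\varphi\in H^1_0(\Om')$ and $\dive E^0=0$. On a bounded Lipschitz domain, a field whose curl, divergence and tangential trace are in $L^2$ belongs to $H^{1/2}$, with the corresponding estimate \cite{Co}. Thus $E^0\to0$ in $L^2$. Testing with $\nabla\ov\varphi$ gives $\nabla\varphi\to0$. Testing with $\ov E$ then gives first $E_T\to0$ and next $H\to0$. This contradicts the normalization.

Finally, \eqref{recip} follows by testing each equation with the other electric field. The flux at infinity vanishes by the radiation condition.
\end{proof}

A \emph{local Green operator} on a ball $B$ is a bounded operator $R$ on $L^2(B)^6$ with $\M R=I$ and $R^t=R$. By transposition, $R\M\phi=\phi$ for compactly supported $\phi$. Theorem \ref{wp} supplies such an operator on every ball in $\Om$. Put $\Phi(x)=1/(4\pi|x|)$.

\begin{lemma}\label{green}
Let $\eps,\mu\in C^{1,1}(B)$ have positive real parts, and let $R$ be a local Green operator. Off the diagonal, $R$ has a continuous kernel $G(x,y)=G(y,x)^t$ with $\M_xG=0$, and $|G(x,y)|\le C|x-y|^{-3}$ on compact subsets of $B$. For $x_0\in B$, as $h\to0$,
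\begin{equation}\label{blow}
h^3G(x_0+hx,x_0+hy)\to G^0(x-y),\qquad
G^0=\frac ik\diag\Big(\frac{\nabla^2\Phi}{\eps(x_0)},\ -\frac{\nabla^2\Phi}{\mu(x_0)}\Big),
\end{equation}
locally uniformly for $x\ne y$, together with the first derivatives in $x$.
\end{lemma}

\begin{proof}
If $f$ is supported in $B(y,t)$ and $|x-y|\ge4t$, then (F1) gives $|Rf(x)|\le Ct^{-3/2}\|f\|$. This yields the kernel. Symmetry and (F1) in the variable $y$ yield its bound.

The rescaled operators are uniformly bounded on $L^2$. Every weak limit $(E,H)\in L^2(\R^3)^6$ of the rescaled solutions with source $(J,M)$ satisfies
\[
\curl E=\curl H=0,\qquad \dive(ik\eps(x_0)E-J)=\dive(ik\mu(x_0)H+M)=0.
\]
These equations have a unique $L^2$ solution, given off the support of the source by the kernel $G^0$. Interior estimates upgrade the weak convergence to \eqref{blow}.
\end{proof}

The solution of \eqref{maxwell}--\eqref{rc} is
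\begin{equation}\label{total}
u(\cdot,d,q)=(1-\chi)u^i+Rf^i,\qquad f^i=(\nabla\chi\times H^i,\nabla\chi\times E^i),
\end{equation}
where $u^i=(E^i,H^i)$ and $\chi\in C_c^\infty$ equals one on a large ball. In particular, $E^\infty$ is real analytic in $\hat x$ and in $d$.

\begin{lemma}[Mixed reciprocity relation]\label{mix}
Let $B_r$ contain the scatterers of two configurations, and let $f$ vanish in $B_r$. Then the electric far field pattern $w^\infty$ of $w=(R_1-R_2)f$ satisfies
\[
4\pi q\cdot w^\infty(-d)=\int f\cdot(u_1-u_2)(\cdot,d,q).
\]
\end{lemma}

\begin{proof}
Take $\chi=1$ near $\ov{B_r}$. By \eqref{total} and \eqref{recip}, the right side equals $\int f^i\cdot w$. The field $w=(E^w,H^w)$ is a radiating solution of the free system in $|x|>r$. Therefore this integral equals $\int(\nu\times E^w\cdot H^i+\nu\times H^w\cdot E^i)\,ds$ over a large sphere. By the far field representation formula \cite{CK}, this is the left side.
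\end{proof}

\section{Continuation of a mixed kernel}\label{sec3}

Let $Q_1,Q_2$ be bounded complex square matrices of the same size on an open set $U\subset\R^3$. Put $L_jv=\Delta v+Q_jv$ for columns and $L_2'F=\Delta F+FQ_2$ for rows. A \emph{mixed solution} is a continuous matrix function $K(x,y)$ with $L_1K=0$ in $x$ and $L_2'K=0$ in $y$. For a sphere $S$ with outward normal $\nu$ we write
\[
[F,v]_S=\int_S(\pa_\nu F\,v-F\,\pa_\nu v)\,ds.
\]

\begin{theorem}\label{cont}
Let $B_0\Subset U$ be an open ball, let $x_0\in\pa B_0$, and let $m\ge0$ be an integer. Let $K$ be a mixed solution on $(B_0\times U)\cup(U\times B_0)$ minus the diagonal, with $|K|\le C|x-y|^{-m-1}$. Then there are a ball $O$ centred at $x_0$ and a mixed solution on $O\times O$ minus the diagonal which obeys a bound of the same form and equals $K$ when $x$ or $y$ lies in $B_0$.
\end{theorem}

The proof occupies this section. We shall extend $K$ in $y$ for each fixed $x$, and the following remark then restores the equation in $x$.

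\begin{remark}\label{prop}\rm
Let $K$ be bounded on $O_1\times O_2$, with $O_2$ connected and $L_2'K(x,\cdot)=0$ for each $x$. If $K$ is a mixed solution on $O_1\times O_2'$ for some nonempty open $O_2'\subset O_2$, then it is one on $O_1\times O_2$. Indeed, continuity follows from (F2). For a test row $\phi$, the function $\int(\Delta\phi+\phi Q_1)(x)K(x,y)\,dx$ solves the equation in $y$ and vanishes on $O_2'$, so it vanishes on $O_2$.
\end{remark}

We begin with a common-basis argument of the kind used in \cite{Ze,OA1}.

\begin{lemma}\label{cross}
For every small $r>0$ there are $r'\in(0,r/100)$ and a mixed solution on $A'\times B(x_0,r')$, where $A'=\{r/4<|x-x_0|<2r\}$, which equals $K$ for $y\in B_0$. The same holds with the variables interchanged.
\end{lemma}

\begin{proof}
Let $A=\{r/8<|x-x_0|<3r\}$ and choose a ball $A_0\Subset A\cap B_0$. Let $D_1=B(a,t)\subset B_0$ be tangent to $\pa B_0$ at $x_0$, with $D_2=B(a,2t)\subset B(x_0,r/16)$.

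Restriction to $A_0$ is injective and compact on the space of $L^2(A)$ solutions of $L_1v=0$. Hence this space has an orthonormal basis $(e_i)$ which is orthogonal in $L^2(A_0)$. Put $s_i=\|e_i\|_{L^2(A_0)}$. By (F1), the restriction is a product of arbitrarily many Hilbert--Schmidt restrictions. Thus $\sum s_i^\vartheta<\infty$ for every $\vartheta>0$.

The rows $c_i(y)=s_i^{-2}\int_{A_0}e_i(x)^*K(x,y)\,dx$ solve $L_2'c_i=0$ in $D_2$, and $\|c_i\|_{L^2(D_2)}\le C/s_i$. For $y\in D_1$ we have $K(\cdot,y)=\sum e_ic_i(y)$ in $L^2(A)$, so $\|c_i\|_{L^2(D_1)}\le C$. By (F2), $\|e_i\|_{L^2(A')}\le Cs_i^{2\vartheta}$ for some $\vartheta>0$. By (F2) again, $\|c_i\|_{L^2(B(a,t+r'))}\le Cs_i^{-\vartheta}$ if $r'$ is small. Therefore $\sum e_i(x)c_i(y)$ converges in $L^2(A'\times B(x_0,r'))$ to a mixed solution. It equals $K$ for $y\in D_1$, and so for $y\in B_0$ by unique continuation.
\end{proof}

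Apply the lemma with the variables interchanged for a radius $r_1$. Then apply it as stated with $r_2=r_1'/4$, and put $r_3=r_2'/2$. Let $B(b,h)\subset B_0$ be tangent to $\pa B_0$ at $x_0$, with $h\ll r_3$. In both variables make the Kelvin transformation
\[
v^*(x)=|x|^{-1}v(b+hx/|x|^2),\qquad Q_j^*(x)=h^2|x|^{-4}Q_j(b+hx/|x|^2),
\]
and drop the stars. The ball $B(b,h)$ becomes $\{|x|>1\}$, and $x_0$ becomes a point of the unit sphere. Put $\al_1=h/r_1$, $\al_2=h/r_2$ and $\al=h/r_3$, so that $4\al_1<\al_2<\al/4$. Set $Q_j=0$ in $B_{\al_1}$. We now have three mixed solutions:
\begin{itemize}
\item $K$, for $|x|,|y|>\al_1$ with $\max(|x|,|y|)>1$ and $x\ne y$;
\item $K'$, for $|x|>\al_2/2$ and $\al_1<|y|<2\al_1$, equal to $K$ when $|x|>1$;
\item $K''$, for $\al_2<|x|<2\al_2$ and $|y|>\al$, equal to $K$ when $|y|>1$.
\end{itemize}
Both $\al$ and $\eta:=\max_j\|Q_j\|_{L^\infty(|x|>1/20)}$ tend to zero with $h$. We fix $h$ so that they lie below the thresholds found in the rest of this section, which depend only on $m$ and the size of the matrices.

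\begin{lemma}\label{near}
There is a mixed solution $K_1$ on
$\{1/10<|x|<2,\ 1/20<|y|<5,\ |x-y|>8\al\}$
which equals $K$ for $|y|>4$, and hence for $|x|>1$.
\end{lemma}

\begin{proof}
Let $\zeta_1(y)$ be a cut-off equal to $1$ for $|y|\le5\al_1/4$ and to $0$ for $|y|\ge7\al_1/4$. Let $\zeta_2(y)$ equal $0$ for $|y|\le7/2$ and $1$ for $|y|\ge4$. For $\al_2/2<|x|<3$ put
\[
F_x=\zeta_1K'(x,\cdot)+\zeta_2K(x,\cdot),\qquad\kappa_x=L_2'F_x,
\]
and extend $\kappa_x$ by zero to $B_{\al_1}$. If $L_2u=0$ in $B_5$, then
\[
v(x):=\int\kappa_xu=[K(x,\cdot),u]_{|y|=4}-[K'(x,\cdot),u]_{|y|=5\al_1/4}
\]
solves $L_1v=0$. For $2<|x|<3$, Green's formula gives $v(x)=[K(x,\cdot),u]_{|y-x|=\al}$. For $\al_2<|x|<2\al_2$, the first bracket equals $[K''(x,\cdot),u]_{|y|=2\al}$. On compact subsets of these two shells we therefore have
\[
|v(x)|+|\nabla v(x)|\le C\|u\|_{L^2(B(x,5\al))}.
\]
Cut $v$ off inside the two shells, and apply (F3) for $Q_1$ and then (F1). This gives
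\begin{equation}\label{exp}
\Big|\int\kappa_xu\Big|\le Ce^{\tau(\omega\cdot x+6\al)}\|e^{-\tau\omega\cdot y}u\|_{L^2(B_5)},\qquad 1/10<|x|<2,
\end{equation}
with $C$ independent of $u$, $x$, $\omega$ and $\tau\ge\tau_0$.

Now fix $x$, let $S_\tau$ be given by (F3) for $Q_2$, and define $Y_\tau\in L^2(B_5)$ by $\int Y_\tau g=\int\kappa_xS_\tau g$. Then $L_2'Y_\tau=\kappa_x$. Applying \eqref{exp} to $u=(S_{\tau+1}-S_\tau)g$, we get
\[
\|e^{\tau\omega\cdot y}(Y_{\tau+1}-Y_\tau)\|\le Ce^{\tau(\omega\cdot x+6\al)}.
\]
So, along the integers, $Y_\tau$ converges in $L^2$ on $B_5\cap\{\omega\cdot(y-x)>7\al\}$. Also $\|e^{\tau\omega\cdot y}Y_\tau\|\le Ce^{4\tau}$, because $\kappa_x$ is supported in $\ov{B_4}$. Hence the limit vanishes for $\omega\cdot y>4$. By unique continuation it vanishes at all points of its domain with $|y|>4$.

The domains belonging to two directions $\omega$ have a convex intersection, which contains points with $|y|>4$ unless it is empty. The two limits therefore agree there. Thus the limits define one function $Y$ on $B_5\setminus\ov{B(x,7\al)}$, with $L_2'Y=\kappa_x$ and $Y=0$ for $|y|>4$. Finitely many directions cover the set $|y-x|\ge8\al$, so the bounds are uniform in $x$. Put $K_1(x,\cdot)=F_x-Y$ and use Remark \ref{prop}.
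\end{proof}

To pass from the radius $8\al$ to zero, we expand the flux of $K_1$ in a suitable basis. Let $\Hn_n$ be the space of homogeneous harmonic polynomials of degree $n$ in $z\in\R^3$, with scalar or vector values as needed. Give it the norm $|p|^2=(2n+1)\int_{S^2}|p(z)|^2ds$. The operator $A_j=\pa/\pa z_j$ lowers the degree, and its adjoint is
\[
Z_jp=(2n+1)z_jp-|z|^2A_jp,\qquad p\in\Hn_n.
\]
Direct calculation gives, on $\Hn_n$,
\begin{equation}\label{alg}
[A_j,Z_l]=(2n+1)\delta_{jl}+2M_{jl},\qquad M_{jl}=z_lA_j-z_jA_l,\qquad
\sum_j|Z_jp|^2=(n+1)(2n+3)|p|^2.
\end{equation}
In particular $A_j$, $Z_j$ and $M_{jl}$ have norms $O(n+1)$.

Let $V=Q_2$ on $\{1/20<|y|<3\}$ and $V=0$ elsewhere. For $|x|<2$ write $z=y-x$ and
\[
\|u\|_i=\sup_{t>0}t^{-i}\|u(x+t\,\cdot)\|_{L^2(S^2)},\qquad
\|g\|_i'=\int_0^\infty t^{1-i}\|g(x+t\,\cdot)\|_{L^2(S^2)}\,dt.
\]

\begin{lemma}\label{frame}
Let $\eta$ be small. For $p\in\Hn_n$ there is a unique solution $u=U_xp$ of $\Delta u+Vu=0$ in $\R^3$ with $u=O(|z|^n)$ as $z\to0$ and $u=p(z)+O(|z|^{n-1})$ as $z\to\infty$. It satisfies $\|U_xp\|_n\le2\|p\|_{L^2(S^2)}$. Every solution with $\|u\|_n<\infty$ has this form.

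The map $x\mapsto U_xp$ is $C^{1,1}$, with values in a fixed finite-dimensional space of solutions. There are operators $\wi A_j(x):\Hn_n\to\Hn_{n-1}$ such that
\begin{equation}\label{rec}
\pa_{x_j}U_x=-U_x\wi A_j,\qquad\sum_j\wi A_j^2=0,\qquad
\|\wi A_j-A_j\|\le C\eta,\qquad\|\nabla\wi A_j\|\le C\eta n,
\end{equation}
with $C$ independent of $n$.
\end{lemma}

\begin{proof}
Let $\Phi_l(z,z')$ be the term of degree $l$ in the Taylor series of $\Phi(z-z')$ at $z=0$. Let $H_l$ be the integral operator with kernel $\Phi_l$, and let $\mathcal G_n=\Phi*{}-\sum_{l<n}H_l$. On spherical harmonics of degree $l$, the kernel of $\mathcal G_n$ from radius $t$ to radius $r$, with respect to $t^2dt$, is $(2l+1)^{-1}$ times
\[
\frac{\min(r,t)^l}{\max(r,t)^{l+1}}\quad(l\ge n),\qquad
\big(t^lr^{-l-1}-r^lt^{-l-1}\big)1_{t<r}\quad(l<n).
\]
Both expressions are bounded in modulus by $r^it^{-i-1}$ for $i=n-1$ and for $i=n$. Hence
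\[
\|\mathcal G_ng\|_i\le\|g\|_i'\quad(i=n-1,n),\qquad
\|H_lg\|_{L^2(S^2)}\le(2l+1)^{-1}\|g\|_l'.
\]
Since $V$ vanishes for $|z|>5$, we have $\|Vu\|_i'\le C\eta\|u\|_i$. So for small $\eta$ we may define
\begin{equation}\label{Rn}
U_xp=(I-\mathcal G_nV)^{-1}p,\qquad
\mathcal R_n=(I-\mathcal G_nV)^{-1}\mathcal G_n,\qquad
\|\mathcal R_ng\|_i\le2\|g\|_i'\quad(i=n-1,n).
\end{equation}
If $u$ is a solution with $\|u\|_n<\infty$, then $u-\mathcal G_nVu$ is harmonic with finite norm $\|\cdot\|_n$, and so lies in $\Hn_n$. This proves the first three assertions.

Let $\mathcal P_n$ be the space of solutions which are $O(|y|^n)$ at infinity. Subtracting leading terms shows that $\mathcal P_n=\bigoplus_{l\le n}U_x\Hn_l$. Also $U_xp-U_{x'}p\in\mathcal P_{n-1}$.

Suppose first that $V$ is smooth, so that $U_xp$ is smooth in $x$. The kernel formula gives $\mathcal G_{n+2}(VU_xp)=o(|z|^{n+1})$ as $z\to0$. Hence the Taylor expansion at $x$ is
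\[
(U_xp)(x+z)=\Lambda_np+\Lambda_n'p+O(|z|^{n+2}),\qquad
\Lambda_n=I+H_nVU_x,\quad \Lambda_n'=H_{n+1}VU_x,
\]
and $\|\Lambda_n-I\|+\|\Lambda_n'\|\le C\eta/(n+1)$. Differentiating in $x_j$ at fixed $y$ gives
\[
\pa_{x_j}U_xp=-A_j\Lambda_np+(\pa_j\Lambda_n-A_j\Lambda_n')p+O(|z|^{n+1}).
\]
The left side belongs to $\mathcal P_{n-1}$ and is $O(|z|^{n-1})$. It therefore equals $-U_x\wi A_jp$ for some operator $\wi A_j$. Comparing the terms of degrees $n-1$ and $n$, we find
\[
\wi A_j=\Lambda_{n-1}^{-1}A_j\Lambda_n,\qquad
\pa_j\Lambda_n=A_j\Lambda_n'-\Lambda_{n-1}'\wi A_j.
\]
Thus $\|\nabla\Lambda_n\|\le C\eta$, and \eqref{rec} follows because $\sum A_j^2=0$.

For bounded $V$, mollify. By dominated convergence in \eqref{Rn}, $U_x$ and $\Lambda_n(x)$ converge for every $x$. The bounds above involve only $\|V\|_\infty$, so the Lipschitz bounds and the integrated form of \eqref{rec} pass to the limit.
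\end{proof}

For $1/10<|x|<2$ define
\[
T_xu=[K_1(x,\cdot),u]_{|y-x|=9\al},\qquad b_n(x)p=T_xU_xp\quad(p\in\Hn_n).
\]
We regard the linear map $b_n(x)$ as an element of $\Hn_n$ with matrix values, so that composition with $A_j$ becomes the action of $Z_j$. For a fixed solution $u$ the sphere can be kept fixed locally in $x$, and hence $L_1(T_xu)=0$.

By \eqref{rec}, $(\pa_jT_x)U_x=\pa_jb_n+b_{n-1}\wi A_j$ on $\Hn_n$. Using this twice, we obtain
\[
\Delta b_n+\sum_j\big(2\,\pa_jb_{n-1}\,\wi A_j+b_{n-1}\,\pa_j\wi A_j\big)+Q_1b_n=0.
\]
Consequently $b_n\in H^2_{loc}$ and
\begin{equation}\label{ineq}
|\Delta b_n+2Z\cdot\nabla b_{n-1}|\le C\eta\big(|\nabla b_{n-1}|+n|b_{n-1}|+|b_n|\big),
\end{equation}
with $C$ independent of $n$ and $\al$. The bound on $U_x$ also gives
\begin{equation}\label{apriori}
|b_n|+|\nabla b_n|\le C_\al(11\al)^n\qquad\text{for }1/8\le|x|\le1.
\end{equation}
If $|x|>1$, the sphere can be shrunk to any radius $t$, and then $b_n(x)=O(t^{n-m})$. Thus
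\begin{equation}\label{supp}
b_n(x)=0\qquad\text{for }|x|>1,\ n>m.
\end{equation}

We now extend \eqref{supp} to $|x|>1/2$ by a weighted estimate. For $0<\delta\le1$ put
\[
s=s_\delta(x)=\delta\log\big(1+e^{(1/4-|x|^2)/\delta}\big).
\]
Then $0<s<1$, and $s_\delta\to(1/4-|x|^2)_+$ as $\delta\to0$.

\begin{lemma}\label{key}
There are $\rho\in(0,1/2)$ and $C$ depending only on $m$, and numbers $\theta_\delta>0$, with the following property. Let $c_n\in[1/2,1]$ satisfy $|c_n-c_{n-1}|\le\theta_\delta/n$, and put
\[
\gamma_n=\frac{c_n}{\rho s^3},\qquad w_{m+1}=1,\qquad w_{n+1}=\gamma_nw_n.
\]
Let $a_n\in H^2(\R^3;\Hn_n)$ be supported in $\ov{B_1}$, with $a_n=0$ for $n\le m$ and for all large $n$. Then
\begin{equation}\label{carl}
\sum_{n>m}\int w_{n+1}^2\big(|\nabla a_n|^2+n^3|a_n|^2\big)\le
C\sum_{n>m}\int w_n^2\,|\Delta a_n+2Z\cdot\nabla a_{n-1}|^2.
\end{equation}
\end{lemma}

We postpone the proof and finish that of the theorem.

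\begin{proof}[Proof of Theorem \ref{cont}]
\emph{Step 1: $b_n=0$ for $n>m$ and $|x|>1/2$.}
Assume that $\al\le10^{-4}\rho$. Let $\chi$ be a cut-off equal to $0$ for $|x|\le1/8$ and to $1$ for $|x|\ge1/4$. Set
\[
\mathcal N(\delta)=\sum_{n>m}\int_{B_1}(\rho s_\delta^3)^{-2(n-m)}\big(|\nabla(\chi b_n)|^2+n^3|\chi b_n|^2\big).
\]
Since $s_1>1/6$ on $B_1$, \eqref{apriori} gives $\mathcal N(1)<\infty$.

Suppose that $\mathcal N(\delta')<\infty$ and $s_\delta^3\ge\frac34s_{\delta'}^3$ on $B_1$. Choose admissible $c_n$ which equal $1$ for $n\le n_1$ and $1/2$ for all large $n$. This is possible because $\sum1/n$ diverges. In view of \eqref{supp}, we may apply \eqref{carl} to $a_n=\chi b_n$ for $m<n\le n_2$, with the other $a_n$ equal to zero. The terms on the right are of three kinds.
\begin{itemize}
\item The term $n=m+1$ is $\|\Delta(\chi b_{m+1})\|^2$. It does not depend on $\delta$.
\item For $m+1<n\le n_2$ we use \eqref{ineq}. Since $w_n\le w_{n+1}$, its right side is absorbed when $\eta$ is small. The commutators with $\chi$ are supported in $|x|\le1/4$, where $s_\delta>1/6$. By \eqref{apriori}, their total contribution is bounded independently of $\delta$, $n_1$ and $n_2$.
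\item The term $n=n_2+1$ is at most $C_{n_1,\delta}\,n_2^2(2/3)^{2n_2}\mathcal N(\delta')$. It tends to zero as $n_2\to\infty$.
\end{itemize}
Letting first $n_2\to\infty$ and then $n_1\to\infty$, we get $\mathcal N(\delta)\le C_0$, with $C_0$ independent of $\delta$ and $\delta'$. Every $\delta\in(0,1]$ is reached from $1$ in finitely many such steps. Now let $\delta\to0$. The weights tend to infinity on $|x|>1/2$, and the claim follows.

\emph{Step 2: extension up to the diagonal.}
Fix $x$ with $1/2<|x|<3/2$. Let $\zeta$ be a cut-off equal to $0$ near $\{|z|\le8\al\}$ and to $1$ for $|z|\ge9\al$. Put $\kappa=L_2'(\zeta K_1(x,\cdot))$. Then $\int\kappa u=T_xu$ whenever $\Delta u+Vu=0$.

Let $g\in L^2$ have compact support in $|z|\ge10\al$. By \eqref{Rn}, $\mathcal R_ng-\mathcal R_{n+1}g$ is a solution with finite norm $\|\cdot\|_n$, so it lies in $U_x\Hn_n$. By Step 1, the number $\int\kappa\,\mathcal R_ng$ does not depend on $n>m$. By \eqref{Rn} it is $O((9/10)^n)$, so it is zero.

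Define $Y$ by $\int Yg=-\int\kappa\,\mathcal R_{m+1}g$ for all $g\in L^2$ with compact support not containing $x$. We have just shown that $Y=0$ for $|z|>10\al$. For test functions $\phi$ supported away from $x$ we have $\mathcal R_{m+1}(\Delta+V)\phi=-\phi$. Hence $L_2'Y=\kappa$ for $z\ne0$. Finally, \eqref{Rn} with $i=m$ gives
\[
\|Y(x+t\,\cdot)\|_{L^2(S^2)}\le Ct^{-m-1}.
\]
Thus $\zeta K_1(x,\cdot)-Y$ extends $K_1(x,\cdot)$ to a solution for $y\ne x$. By (F1) it is bounded by $C|x-y|^{-m-1}$, locally uniformly in $x$. By Remark \ref{prop} it is a mixed solution. Undoing the Kelvin transformation gives the required kernel near $(x_0,x_0)$. It agrees with $K$ as stated by unique continuation.
\end{proof}

It remains to establish the weighted estimate.

\begin{proof}[Proof of Lemma \ref{key}]
By density we may take $a_n\in C_c^\infty(B_1)$. Put $\psi=-\log(\rho s^3)$ and $\beta=1/s\ge1$. The function $\sigma(t)=\log(1+e^t)$ is increasing and log-concave, and $|\sigma^{(l)}|\le C_l\sigma^{1-l}$ for $l\ge1$. It follows that on $B_1$, uniformly in $\delta$ and $\rho$,
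\begin{equation}\label{psi}
\nabla^2\psi\ge3I,\qquad|\nabla^l\psi|\le C\beta^l\quad(1\le l\le4),\qquad|\nabla\beta|\le C\beta^2.
\end{equation}
Let $\varphi_n=\log w_n=(n-m-1)\psi+\text{const}$. Define
\[
f_n=w_na_n,\qquad F_n=\gamma_nf_n,\qquad
P_n=(\nabla-\nabla\varphi_n)^2,\qquad X_n=Z\cdot(\nabla-\nabla\varphi_n).
\]
Then $P_n^*=(\nabla+\nabla\varphi_n)^2$ and $X_n^*=-A\cdot(\nabla+\nabla\varphi_n)$. The sum on the right of \eqref{carl} is
\[
\mathcal S=\sum_n\|P_{n+1}f_{n+1}+2X_{n+1}F_n\|^2.
\]
Expanding the squares, and using $\gamma_nX_{n+1}^*P_{n+1}=X_n^*P_{n+2}\gamma_n$, we obtain the identity
\begin{align}
\mathcal S={}&\sum_n\|P_n^*f_n+2X_{n+2}^*(\gamma_nf_{n+1})\|^2
+4\sum_n\Big(\|X_{n+1}F_n\|^2-\frac{c_{n-1}^2}{c_n^2}\|X_{n+1}^*F_n\|^2\Big)\notag\\
&+\sum_n\big(\|P_nf_n\|^2-\|P_n^*f_n\|^2\big)
+4\sum_n\Re\big\langle D_n(\gamma_nf_{n+1}),f_n\big\rangle,\label{ident}
\end{align}
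where $D_n=X_n^*P_{n+2}-P_nX_{n+2}^*$. We shall compare all terms with
\[
\mathcal E_n=\int\big(n\beta^{-2}|\nabla F_n|^2+n^3|F_n|^2\big).
\]

\emph{The main term.} Write $F=F_n$, $\varphi=\varphi_{n+1}$ and $v=(\nabla+\nabla\varphi)F$, and let subscripts on $\varphi$ now denote derivatives. Integration by parts and \eqref{alg} give
\begin{equation}\label{In}
I_n:=\|X_{n+1}F\|^2-\|X_{n+1}^*F\|^2=\int\mathcal Q(v)+2\int\sum_{j,l}\varphi_{jl}\langle Z_lF,Z_jF\rangle,
\end{equation}
where $\mathcal Q(v)=(2n+1)|v|^2+2\sum_{j,l}\langle M_{jl}v_j,v_l\rangle$.

We claim that $\mathcal Q(v)\ge|v|^2$. On $\Hn_n$ our inner product is a multiple of the Fischer product, for which $z_j$ is the adjoint of $A_j$. In that product,
\[
\sum_{j,l}\langle M_{jl}v_j,v_l\rangle=\Big|\sum_jA_jv_j\Big|^2-\sum_{j,l}\langle A_lv_j,A_jv_l\rangle\ge-\sum_{j,l}|A_lv_j|^2=-n|v|^2,
\]
which proves the claim. We now draw three lower bounds from \eqref{In}.

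First, $\nabla^2\varphi\ge3(n-m)I$, so \eqref{alg} gives $I_n\ge c\int n^3|F|^2$, with $c=c(m)>0$.

Second, \eqref{alg} gives $|(e\cdot Z)F|^2\ge|F|^2$ for every real unit vector $e$. Diagonalizing $\nabla^2\varphi$, we get
\[
I_n\ge\|v\|^2+2\int\Delta\varphi\,|F|^2=\|(\nabla-\nabla\varphi)F\|^2=\|w_{n+1}\nabla a_n\|^2.
\]

Third, $I_n\ge\int\beta^{-2}\mathcal Q(v)$. Since $M_{jl}=-M_{lj}$,
\[
\int\beta^{-2}\sum_{j,l}\langle M_{jl}\pa_jF,\pa_lF\rangle=-\int\sum_{j,l}\pa_l(\beta^{-2})\langle M_{jl}\pa_jF,F\rangle.
\]
Using $|\nabla\varphi|\le Cn\beta$ and \eqref{psi}, we find
\begin{align*}
I_n&\ge\int\big((2n+1)\beta^{-2}|\nabla F|^2-Cn^2\beta^{-1}|\nabla F||F|-Cn^3|F|^2\big)\\
&\ge\int\big(n\beta^{-2}|\nabla F|^2-C'n^3|F|^2\big).
\end{align*}
Combining the three bounds gives
\begin{equation}\label{good}
I_n\ge c\big(\mathcal E_n+\|w_{n+1}\nabla a_n\|^2\big).
\end{equation}

\emph{The errors.} We have $\|X_{n+1}^*F_n\|^2\le Cn(\sup_{B_1}\beta^2)\mathcal E_n$. Hence replacing $c_{n-1}^2/c_n^2$ by $1$ in \eqref{ident} costs at most $C\theta_\delta(\sup_{B_1}\beta^2)\mathcal E_n$.

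Put $e_n=|\nabla f_n|^2+n^2\beta^2|f_n|^2$. Since $\gamma_n\ge\beta^3/(2\rho)$ and $|\nabla\gamma_n|\le C\beta\gamma_n$,
\begin{equation}\label{small}
\int n\beta\gamma_ne_n\le C\rho\,\mathcal E_n.
\end{equation}
With $\varphi=\varphi_n$, the usual commutator formula reads
\[
\|P_nf_n\|^2-\|P_n^*f_n\|^2=\int\Big(8\sum_{j,l}\varphi_{jl}\big(\langle\pa_jf_n,\pa_lf_n\rangle+\varphi_j\varphi_l|f_n|^2\big)-2\Delta^2\varphi\,|f_n|^2\Big).
\]
Its modulus is at most $C\int n\beta^2e_n\le C\rho\,\mathcal E_n$.

For the last sum in \eqref{ident}, write
\[
D_n=X_n^*(P_{n+2}-P_n)+[X_n^*,P_n]+P_n(X_n^*-X_{n+2}^*).
\]
Here $X_n^*-X_{n+2}^*=2A\cdot\nabla\psi$. Also $P_{n+2}-P_n$ equals $-4\nabla\psi\cdot\nabla$ plus a function which is $O(n\beta^2)$ and has gradient $O(n\beta^3)$. It follows that $D_n=\sum_jA_jD_{n,j}$ with scalar operators $D_{n,j}$ of second order. Their coefficients of orders $2$, $1$ and $0$ are $O(\beta)$, $O(n\beta^2)$ and $O(n^2\beta^3)$, and the leading coefficients have gradient $O(\beta^2)$. One integration by parts and \eqref{small} now give
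\[
|\langle D_n(\gamma_nf_{n+1}),f_n\rangle|\le C\int n\beta\gamma_n\sqrt{e_ne_{n+1}}\le C\rho(\mathcal E_n+\mathcal E_{n+1}).
\]
Choose first $\rho$ and then $\theta_\delta$ so small that \eqref{good} absorbs all the errors. Discarding the first sum in \eqref{ident}, we obtain \eqref{carl}.
\end{proof}

\section{Unique determination of the medium}\label{sec4}

We first treat a region without interfaces.

\begin{lemma}\label{smooth}
Let $\eps_j,\mu_j\in C^{1,1}(B)$ have positive real parts, and let $G_j$ be the kernels of local Green operators, $j=1,2$. Let $B_0\Subset B$ be a ball. If the coefficients agree in $B_0$ and $G_1=G_2$ on $B_0\times B_0$, then the coefficients agree in a neighbourhood of $\pa B_0$.
\end{lemma}

\begin{proof}
Put $K=G_1$ for $y\in B_0$ and $K=G_2$ for $x\in B_0$. The columns of $K$ solve $\M_1u=0$ in $x$, and its rows solve $\M_2u=0$ in $y$. By \eqref{schr} and Lemma \ref{green}, Theorem \ref{cont} applies to $S_1(x)K(x,y)S_2(y)$ with $m=2$. So $K$ extends to $O\times O$ minus the diagonal, where $O$ is a ball about any given point of $\pa B_0$, and $|K|\le C|x-y|^{-3}$.

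For fixed $x$, the function $(\M_{1,x}K)S_2(y)$ solves the second order system in $y\in O\setminus\{x\}$ and vanishes for $y\in B_0$. Hence it vanishes identically. The same argument applies in the other variable, so the extension satisfies both Maxwell systems.

Let $u=(E,H)$ solve $\M_2u=0$ near $x\in O$. Choose a compactly supported field $\wi u$ in $H(\curl)$ which equals $u$ near $x$, and put
\[
Tu(x)=\int K(x,y)\,\M_2\wi u(y)\,dy.
\]
By the symmetry of $\M_2$, this does not depend on the choice of $\wi u$. We have $\M_1Tu=0$, and $Tu=u$ in $B_0$.

We claim that $u(x)=0$ implies $Tu(x)=0$. Put $z=y-x$ and $\phi_E(y)=\int_0^1E(x+tz)\cdot z\,dt$, and define $\phi_H$ in the same way. Since $E$ and $\curl E$ are $O(|z|)$, both $\phi_E$ and
\[
E-\nabla\phi_E=\int_0^1\curl E(x+tz)\times tz\,dt
\]
are $O(|z|^2)$, and likewise for $H$. Let $\chi$ be a cut-off about $x$ at scale $h$, and take $\wi u=\chi u+(\phi_E\nabla\chi,\phi_H\nabla\chi)$. Then
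\[
\M_2\wi u=\big(\nabla\chi\times(H-\nabla\phi_H)+ik\eps_2\phi_E\nabla\chi,\ \nabla\chi\times(E-\nabla\phi_E)-ik\mu_2\phi_H\nabla\chi\big).
\]
This field is $O(h)$ and is supported where $|z|\sim h$. Thus $Tu(x)=O(h)$, which proves the claim.

Next, at any point there are local solutions with prescribed values of $u$ and prescribed symmetric trace-free parts of $\nabla E$ and $\nabla H$. To see this, note that these $16$ quantities, evaluated at $0$, are linearly independent on the columns of $G^0(\cdot-y)$, $y\ne0$. Otherwise $a\cdot\nabla\Phi+\sum\sigma_{jl}\pa_j\pa_l\Phi$ would be constant for a nonzero pair $(a,\sigma)$ with $\sigma$ symmetric and trace-free, which is impossible. Finitely many poles $y$ therefore suffice, and by \eqref{blow} the same is true for $G_2$ with nearby poles.

It follows that $Tu=\mathcal A(x)u$ for a $6\times6$ matrix $\mathcal A\in C^1(O)$. At a zero of $u$, the Jacobians of $E$ and $H$ are arbitrary symmetric trace-free matrices, and those of the two parts of $Tu$ must be symmetric. So each $3\times3$ block $a$ of $\mathcal A$ has the property that $a\sigma$ is symmetric for all symmetric trace-free $\sigma$. Taking $\sigma=\diag(1,-1,0)$ in every orthonormal frame shows that $a$ is scalar. Hence $Tu=(a_1E+a_2H,\ a_3E+a_4H)$ with scalar functions $a_i$.

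The equation $\M_1Tu=0$ contains the identity
\[
\nabla a_1\times E+\nabla a_2\times H+ik(a_1\mu_2H-a_2\eps_2E)=ik\mu_1(a_3E+a_4H).
\]
Since $E$ and $H$ are arbitrary at each point, the antisymmetric parts give $\nabla a_1=\nabla a_2=0$. The other equation gives $\nabla a_3=\nabla a_4=0$. Thus $\mathcal A$ is constant, and it equals $I$ because it does so in $B_0$. Therefore $\M_1u=\M_2u$ for all these solutions, so $\eps_1=\eps_2$ and $\mu_1=\mu_2$ in $O$.
\end{proof}

Consider now two configurations. We say that they have \emph{equal response} on an open set $W\subset\Om_1\cap\Om_2$ if their coefficients agree almost everywhere in $W$, and $R_1f=R_2f$ in $W$ for all sources $f$ which vanish outside $W$.

\begin{lemma}\label{resp}
Suppose that two configurations have equal response on a nonempty open set $W_0$. Let $W\supset W_0$ be a connected open subset of $\Om_1\cap\Om_2$ on which the coefficients agree. Then the responses are equal on $W$. They remain equal if the same bounded change is made to both media in a bounded part of $W$, provided that the changed problems are uniquely solvable.
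\end{lemma}

\begin{proof}
For $f$ in $W_0$, Lemma \ref{ucp} gives $(R_1-R_2)f=0$ in $W$. By \eqref{recip}, for $f$ in $W$ we have $(R_1-R_2)f=0$ in $W_0$, and hence again in $W$.

Let $u$ solve the first changed problem, $(\M_1+\Theta)u=f$. Then $u=R_1(f-\Theta u)$. The field $R_2(f-\Theta u)$ equals $u$ in $W$, so it solves the second changed problem.
\end{proof}

From now on we assume equal response on a ball $W_0$. Let $W$ be the largest connected open subset of $\Om_1\cap\Om_2$ which contains $W_0$ and on which the coefficients agree almost everywhere. Since a Lipschitz domain is the interior of its closure, $W$ satisfies the hypothesis of Lemma \ref{geom} for every $N\subset\Om_1$. We apply that lemma to the family consisting of $\Om_2$ and the cells of both configurations.

\begin{lemma}\label{change}
Let $D\subset\Om_1$ be of type (ii), and suppose that $\Sigma$ is part of a cell boundary of the second configuration. Then both media can be changed in the same way in $D^+$ so that the first becomes $C^{1,1}$ near $x_0$, while unique solvability, reciprocity and equal response on $W$ are preserved.
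\end{lemma}

\begin{proof}
If $\Sigma$ is not part of a cell boundary of the first configuration, no change is needed. Otherwise let $\wi\eps_1,\wi\mu_1$ be $C^{1,1}$ extensions of its coefficients in $D^-$. By a convex interpolation with a smooth cut-off of small support, make the coefficients in $D^+$ equal to the constants $\wi\eps_1(x_0),\wi\mu_1(x_0)$ near $x_0$. This gives two configurations, so Theorem \ref{wp} applies.

Next replace these constants by $\wi\eps_1,\wi\mu_1$ in $D^+\cap B(x_0,r)$. This change is $O(r)$ in $L^\infty$. For small $r$, a Neumann series shows that unique solvability and reciprocity persist. Lemma \ref{resp} completes the proof.
\end{proof}

The following argument with singular sources goes back to Isakov \cite{Is}; compare \cite{Ha,LZY,WY}.

\begin{lemma}\label{medium}
The set $W$ has no boundary point in $\Om_1\cap\Om_2$.
\end{lemma}

\begin{proof}
Otherwise apply Lemma \ref{geom} with $N=\Om_1\cap\Om_2$. In case (i), choose a ball in $W$ whose closure lies in $D$ and touches $\pa W$. Lemma \ref{smooth} shows that the coefficients agree near the point of contact. This contradicts the maximality of $W$.

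In case (ii) we may interchange the indices, so that $\Sigma$ is part of a cell boundary of the second configuration. Make the change of Lemma \ref{change}. It suffices to show that the second medium is then also $C^{1,1}$ near $x_0$. For then Lemma \ref{smooth} applies as in case (i), and the coefficients in $D^-$ have not been changed.

Let $\wi\eps_2,\wi\mu_2$ be $C^{1,1}$ extensions of the coefficients of the second medium in $D^-$, and let $\wi\M_2$ be the corresponding operator. The construction in Lemma \ref{change}, applied to the second configuration alone, gives a local Green operator $\wi R_2$ for $\wi\M_2$. Work in a small ball about $x_0$ in which $\eps_1,\mu_1$ are $C^{1,1}$ and $\wi R_2$ is defined. Put
\[
\Theta=\diag\big((\wi\eps_2-\eps_1)I,\ (\mu_1-\wi\mu_2)I\big).
\]
Let $x_1\in\Sigma$ be a point of differentiability of the graph in this ball, with unit normal $\nu$ pointing into $W$. Let $\phi\in C_c^\infty(B_{1/2})$ be radial with integral one, and let $e\in\R^6$ be a coordinate vector. For small $h$ the source
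\[
f_h(x)=h^{-3}\phi\big((x-x_1)/h-\nu\big)\,e
\]
is supported in $W$. Put $u=R_1f_h$, $v=\wi R_2f_h$ and $w=(R_2-R_1)f_h$. Then $w=0$ in $W$, and hence $\wi\M_2w=-ik1_{D^-}\Theta u$. Also $\|w\|_{L^2}\le Ch^{-3/2}$ locally.

Test the equation for $w$ with $\chi v$, where $\chi$ is a fixed cut-off equal to one near $x_1$. We have $\wi\M_2v=0$ near $\ov{D^-}$, and $v$ is uniformly bounded on the support of $\nabla\chi$. Therefore
\begin{equation}\label{Ih}
I_h:=\int_{D^-}\chi\,v\cdot\Theta u=O(h^{-3/2}).
\end{equation}
Substitute $x_1+hx$ for the variable of integration. The domain tends to the half-space $x\cdot\nu<0$. By Lemma \ref{green}, $h^3u$ and $h^3v$ are bounded there by $C(1+|x|)^{-3}$. They converge to the fields $G^0(x-\nu)e$ of the respective media.

Take $e=(e',0)$ with $e'\in\R^3$. Dominated convergence gives
\[
h^3I_h\to-\frac{(\wi\eps_2-\eps_1)(x_1)}{k^2\eps_1(x_1)\wi\eps_2(x_1)}\int_{x\cdot\nu<0}|\nabla^2\Phi(x-\nu)e'|^2\,dx.
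\]
By \eqref{Ih}, $\wi\eps_2=\eps_1$ at $x_1$. Taking $e=(0,e')$ gives $\wi\mu_2=\mu_1$ there. Almost every point of the graph is a point of differentiability, so $\Theta=0$ on $\Sigma$ near $x_0$.

Consequently $\Theta(x_1+hx)/h\to(x\cdot\nu)\,\pa_\nu\Theta(x_1)$, and this quotient is bounded by $C|x|$. For $e=(e',0)$ we now obtain
\[
h^2I_h\to-\frac{\pa_\nu(\wi\eps_2-\eps_1)(x_1)}{k^2\eps_1(x_1)^2}\int_{x\cdot\nu<0}(x\cdot\nu)\,|\nabla^2\Phi(x-\nu)e'|^2\,dx.
\]
This limit is again zero by \eqref{Ih}, and the same reasoning applies to $\mu$. Thus $\Theta$ and $\nabla\Theta$ vanish on $\Sigma$ near $x_0$. It follows that $1_{D^-}\Theta$ is $C^{1,1}$ there, as required.
\end{proof}

\section{Unique determination of the obstacle and its property}\label{sec5}

We write $\mathscr B_1=\mathscr B_2$ if the sets $\G_I$ of the two configurations agree up to a null set and $\lambda_1=\lambda_2$ almost everywhere.

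\begin{theorem}\label{nearfield}
If two configurations, bounded or unbounded, have equal response on some ball, then $\Om_1=\Om_2$, $\eps_1=\eps_2$ and $\mu_1=\mu_2$ almost everywhere, and $\mathscr B_1=\mathscr B_2$.
\end{theorem}

\begin{proof}
Suppose that $W\ne\Om_1$. Then $\pa W$ meets $\Om_1$, and we apply Lemma \ref{geom} with $N=\Om_1$. By Lemma \ref{medium}, the resulting point $x_0$ lies on $\pa\Om_2$. So we are in case (ii), with $\Sigma\subset\pa\Om_2$.

Make the change of Lemma \ref{change}. For a source $f$ compactly supported in $W$, the field $R_1f$ is $C^1$ near $\Sigma$ in a ball about $x_0$, and it equals $R_2f$ in $W$. It therefore satisfies the boundary condition of the second obstacle almost everywhere on this part of $\Sigma$. At a point $x$ with a normal, that condition includes a relation $\ell_x\cdot u(x)=0$ with $0\ne\ell_x\in\C^6$ independent of $u$. Using a countable dense set of sources, we find a point $x$ such that $\ell_x^tG_1(x,y)=0$ for all $y\in W$ near $x$. But $G^0$ is invertible on the unit sphere, so by \eqref{blow} the matrix $G_1(x,y)$ is invertible for all $y\ne x$ close to $x$. This is a contradiction.

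Hence $W=\Om_1$, and by symmetry $W=\Om_2$. The media therefore agree, and $R_1=R_2$ by Lemma \ref{resp}.

It remains to compare the boundary conditions. The traces $E_T$ of the fields $R_1f$ are dense among the tangential fields in $L^2(\G_I^{(1)})$. Indeed, if $g$ annihilates all of them, then by \eqref{recip} the solution with data $(0,g)$ vanishes, and \eqref{weak} gives $g=0$. Each field $R_1f=R_2f$ satisfies both boundary conditions, so
\[
E_T=0\quad\text{on }\G_I^{(1)}\cap\G_C^{(2)},\qquad
(\lambda_1-\lambda_2)E_T=0\quad\text{on }\G_I^{(1)}\cap\G_I^{(2)}.
\]
By density, the first set is null and $\lambda_1=\lambda_2$ on the second. Interchanging the indices completes the proof.
\end{proof}

We can now state the main result.

\begin{theorem}\label{main}
Let $k>0$, and let two configurations satisfy {\rm(A1)--(A3)}. Suppose that
\[
E_1^\infty(\hat x,d,q)=E_2^\infty(\hat x,d,q)
\]
for all $q\in\R^3$, all $\hat x$ in a nonempty open subset of $S^2$, and all $d$ in a nonempty open subset of $S^2$. Then $\Om_1=\Om_2$, $\eps_1=\eps_2$ and $\mu_1=\mu_2$ almost everywhere, and $\mathscr B_1=\mathscr B_2$. In particular, the two media have the same discontinuities.
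\end{theorem}

\begin{proof}
By analyticity the patterns agree for all $\hat x$ and $d$. By Rellich's lemma the total fields agree outside a large ball $B_r$. Lemma \ref{mix} and Rellich's lemma then give equal response on $\{|x|>r\}$. Theorem \ref{nearfield} applies.
\end{proof}

Theorem \ref{nearfield} also settles the boundary value problem with local data. Neither the inaccessible boundary nor the boundary values of the coefficients need to be known.

\begin{corollary}\label{local}
Let $\Om_1,\Om_2$ be bounded Lipschitz domains with coefficients as in {\rm(A2)}, not necessarily absorbing. Suppose that the domains coincide in a coordinate cylinder $D$ about a common boundary point, and put $\G=D\cap\pa\Om_j$. If the two sets
\[
\big\{(\nu\times E,\nu\times H)|_\G:\ E,H\in H(\curl;\Om_j),\ \M_j(E,H)=0,\ \operatorname{supp}(\nu\times E)\subset\G\big\}
\]
are equal, then $\Om_1=\Om_2$, and $\eps_1=\eps_2$ and $\mu_1=\mu_2$ almost everywhere.
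\end{corollary}

\begin{proof}
Write $D\cap\Om_j=D\cap\{x_3>\gamma(x')\}$. Attach to both domains, along its top, a cell
\[
W_0=\{|x'|<r,\ t<x_3<\gamma(x')\}\Subset D,
\]
where $t<\min\gamma$ on $|x'|\le r$. Put $\eps=1+i$ and $\mu=1$ in $W_0$, and make the whole new boundary perfectly conducting. This gives two bounded configurations.

For $f$ in $W_0$, the Cauchy data of $R_1f$ on $\G$ belong to the first set. They are therefore the data of a solution in $\Om_2$. Joining that solution to $R_1f|_{W_0}$ produces a solution of the second problem, which must be $R_2f$. So the responses are equal on $W_0$, and Theorem \ref{nearfield} applies.
\end{proof}

The two corollaries on rotational symmetry in \cite{LZY} extend to the present class.

\begin{corollary}
If $E^\infty(\mathcal O\hat x,\mathcal Od,\mathcal Oq)=\mathcal OE^\infty(\hat x,d,q)$ for all $\hat x,d,q$ and all rotations $\mathcal O$, then the configuration is rotation invariant. Among rotation invariant configurations, each is determined by $E^\infty(\hat x,d,q)$ for one $d$ and all $\hat x$ and $q$.
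\end{corollary}

\begin{proof}
Under the first hypothesis, the configuration and each of its rotations have the same far field pattern. For an invariant configuration the displayed identity holds, so the data for one direction give the data for all directions. Both assertions follow from Theorem \ref{main}.
\end{proof}

We do not claim that piecewise $C^{1,1}$ regularity is optimal. It is used to make the potential in \eqref{schr} bounded, and our proof does not reach piecewise Lipschitz coefficients. Anisotropic media, for which uniqueness can hold only up to a change of variables, are not treated. Nor do we address the recovery of a general obstacle from a single incident wave.

\end{document}
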